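\documentclass[reqno,12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\mm}{\mathfrak m}
\newcommand{\sfd}{{\sf d}}
\newcommand{\dd}{\,{\mathrm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Ch}{\operatorname{Ch}}
\newcommand{\Fi}{{\sf I}}
\newcommand{\Heat}{{\sf H}}
\newcommand{\PP}{\mathscr P_2(X)}
\newcommand{\Act}{\mathcal A}
\newcommand{\slope}{|\nabla^-\!\Ent|}
\newcommand{\ggamma}{\boldsymbol\gamma}
\newcommand{\ttheta}{\boldsymbol\theta}
\newcommand{\ppi}{\boldsymbol\pi}

\title{Heat flow and steepest descent of the entropy\\ in metric measure spaces without curvature bounds}
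\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the Jordan--Kinderlehrer--Otto scheme for the entropy converges to the heat flow in every complete and separable metric measure space with subgaussian volume growth. Under doubling and Poincar\'e assumptions we show that the squared Wasserstein slope of the entropy is the Fisher information, so that the heat flow is also the unique curve of maximal slope. Neither a curvature bound nor the linearity of the heat flow is required.
\end{abstract}

\tableofcontents

\section{Introduction}

Since the work of Jordan, Kinderlehrer and Otto \cite{JKO} the heat equation has had two variational descriptions. It is the gradient flow of the Dirichlet energy in $L^2$, and it is the gradient flow of the entropy $\Ent(\rho\mm)=\int\rho\log\rho\dd\mm$ for the Wasserstein distance $W_2$. Both descriptions make sense in a metric measure space $(X,\sfd,\mm)$. The first one, applied to Cheeger's energy, always produces a semigroup $\Heat_t$, possibly nonlinear. The second one can be read in two standard ways. One can iterate the minimization
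\begin{equation}\label{eq:JKO}
J_\tau\mu:=\operatorname*{argmin}_\nu\ \Ent(\nu)+\frac{W_2^2(\mu,\nu)}{2\tau}
\end{equation}
and let $\tau\downarrow0$. Or one can look for curves of maximal slope, namely solutions of
\begin{equation}\label{eq:maxslope}
\Ent(\mu_T)+\frac12\int_0^T|\dot\mu_t|^2\dd t+\frac12\int_0^T\slope^2(\mu_t)\dd t\leq\Ent(\mu_0)
\qquad\forall T\geq0,
\end{equation}
where $\slope$ is the descending slope for $W_2$. The identification problem asks whether these procedures give back $\Heat_t$.

A positive answer under curvature bounds was found for Riemannian and Finsler manifolds \cite{Erbar,OhtaSturm} and for Alexandrov spaces \cite{GKO}. The general theorem is due to Ambrosio, Gigli and Savar\'e \cite{AGS14}, see also \cite{AES}, and it is conditional: the slope must be lower semicontinuous. They show that this amounts to the identity
\begin{equation}\label{eq:slopefisher}
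\slope^2(\rho\mm)=4\int_X|D\sqrt\rho|^2\dd\mm
\end{equation}
between squared slope and Fisher information, and they verify it in $CD(K,\infty)$ spaces using the geodesic semiconvexity of the entropy. Where this convexity fails, the problem has been studied one class of spaces at a time. We mention Heisenberg groups \cite{Juillet}, Carnot groups \cite{AmbrosioStefani}, groups with a weak Bakry--\'Emery estimate \cite{Stefani}, nonconvex domains with regular boundary \cite{LierlSturm} and metric graphs \cite{EFMM}. Each proof uses the special structure at hand. To our knowledge the convergence of \eqref{eq:JKO} for general spaces and data has remained open, and so has the validity of \eqref{eq:slopefisher} for all densities, already in the Heisenberg group.

In this paper we answer both questions. Assuming only that $\int e^{-c\,\sfd^2(x,x_0)}\dd\mm<\infty$ for all $c>0$, we prove in Theorem~\ref{thm:JKO} that
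\begin{equation}\label{eq:introconv}
\lim_{\tau\downarrow0}\ \sup_{0\leq t\leq T}\bigl\|J_\tau^{\lceil t/\tau\rceil}\rho-\Heat_t\rho\bigr\|_{L^1(X,\mm)}=0
\end{equation}
for every probability density $\rho$ with finite second moment. The space need not be locally compact or connected, and $\rho$ may have infinite entropy. If $\mm$ is doubling and a $2$-Poincar\'e inequality holds (somewhat less is enough), we prove \eqref{eq:slopefisher} for all densities in Theorem~\ref{thm:slope}. We deduce in Theorem~\ref{thm:flows} that the heat flow is the only solution of \eqref{eq:maxslope}. This covers at once all compact sub-Riemannian manifolds, Carnot groups, Lipschitz domains and Muckenhoupt weights. The second result does need a hypothesis: there are doubling spaces in which \eqref{eq:slopefisher} fails and \eqref{eq:maxslope} has no solution for some bounded initial density.

Our starting point is the method used in \cite{AGS13} to identify relaxed and weak gradients. There, the entropy dissipated along a curve of measures is estimated twice: through the Hopf-Lax formula and Kantorovich duality, and through a test plan representing the curve. Because the two estimates match, the objects involved must agree. We use the estimate by test plans to recognize the limits of \eqref{eq:JKO}, together with Gigli's convexity argument for uniqueness \cite{Gigli}. This works only for bounded densities, as an example shows, and we reach all data by proving that $J_\tau$ is a contraction of $L^1$ in any space. For \eqref{eq:slopefisher} we use the Hopf-Lax formula $Q_t$ to bound the entropy gained in one step of length $t$ by
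$$
\int_X\rho\,(g-Q_tg)\dd\mm+\int_X\bigl(\rho\log\rho-\rho g-\rho+e^g\bigr)\dd\mm ,
$$
where the Lipschitz function $g$ is at our disposal. The main work is to choose $g$, depending on $t$, so that this sum is $t/2$ times the Fisher information up to $o(t)$, even if $\rho$ is unbounded or vanishes. The sharp constant comes from the density in energy of Lipschitz functions proved in \cite{AGS13}.

Here is the plan of the paper. Section~\ref{sec:prelim} collects the known results that we use. Section~\ref{sec:dissipation} studies the version of \eqref{eq:maxslope} in which the Fisher information replaces the squared slope. Section~\ref{sec:scheme} contains the maximum principle and the contraction property for \eqref{eq:JKO}, and Section~\ref{sec:hopflax} the construction of $g$. The three main theorems are proved in Section~\ref{sec:main}. Section~\ref{sec:comments} lists some spaces covered by the theory and gives the two counterexamples.

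\section{Preliminary material}\label{sec:prelim}

Throughout, $(X,\sfd)$ is complete and separable, $x_0\in X$ is fixed, and $\mm$ is a Borel measure with full support such that
\begin{equation}\label{eq:growth}
Z_c:=\int_Xe^{-c\,\sfd^2(x,x_0)}\dd\mm(x)<\infty\qquad\forall c>0.
\end{equation}
In particular $\mm$ is finite on bounded sets. Every finite measure satisfies \eqref{eq:growth}. We write $\|\cdot\|_p$ for the norm of $L^p(X,\mm)$.

\subsection{Curves of measures}

We denote by $\PP$ the set of Borel probability measures with $M_2(\mu):=\int\sfd^2(x,x_0)\dd\mu<\infty$. By a \emph{density} we mean a function $\rho\geq0$ with $\rho\mm\in\PP$, and we often identify $\rho$ with $\rho\mm$. Recall that $W_2^2$ is jointly convex and narrowly lower semicontinuous.

By a \emph{curve} in $\PP$ we always mean a locally absolutely continuous map $[0,\infty)\ni t\mapsto\mu_t\in(\PP,W_2)$ whose metric speed $|\dot\mu_t|$ belongs to $L^2(0,T)$ for all $T$. We shall use Lisini's superposition principle \cite{Lisini}.

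\begin{proposition}\label{prop:lisini}
For every curve $(\mu_t)$ and every $T>0$ there is a probability measure $\ppi$ on $C([0,T],X)$, concentrated on absolutely continuous paths, whose marginal at time $t$ is $\mu_t$ and such that $\int|\dot\gamma_t|^2\dd\ppi(\gamma)=|\dot\mu_t|^2$ for a.e.\ $t\in(0,T)$.
\end{proposition}

\subsection{Weak gradients}

The asymptotic Lipschitz constant of $f$ is $\Lip_a(f,x):=\lim_{r\downarrow0}\Lip(f,B_r(x))$. Cheeger's energy $\Ch$ is the lower semicontinuous envelope in $L^2(X,\mm)$ of the functional $\frac12\int\Lip_a(f,\cdot)^2\dd\mm$, defined on Lipschitz functions with bounded support. Its finiteness domain is the Banach space $W^{1,2}$, with norm $\|f\|_{1,2}^2:=\|f\|_2^2+2\Ch(f)$.

A \emph{test plan} is a probability measure $\ppi$ on absolutely continuous paths $\gamma:[a,b]\to X$ with $\iint|\dot\gamma_t|^2\dd t\dd\ppi<\infty$ and with all time marginals bounded by a fixed multiple of $\mm$. A function $g\geq0$ is a \emph{weak upper gradient} of $f$ if $|f(\gamma_b)-f(\gamma_a)|\leq\int_a^bg(\gamma_t)|\dot\gamma_t|\dd t$ for $\ppi$-a.e.\ $\gamma$ and every test plan $\ppi$. The next statement is the main result of \cite{AGS13}, in the form given in Section~8 of that paper; see also \cite{ACDM}.

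\begin{theorem}\label{thm:weak}
A function $f\in L^2(X,\mm)$ belongs to $W^{1,2}$ if and only if it has a weak upper gradient in $L^2(X,\mm)$. In this case the least one, denoted by $|Df|$, satisfies $\Ch(f)=\frac12\int|Df|^2\dd\mm$. Moreover there are Lipschitz functions $f_n$ with bounded support such that $f_n\to f$ and $\Lip_a(f_n,\cdot)\to|Df|$ in $L^2(X,\mm)$.
\end{theorem}

We recall that $|Df|=0$ a.e.\ on $\{f=0\}$, and that $|D\psi(f)|\leq|\psi'(f)||Df|$ if $\psi$ is Lipschitz and $C^1$ with $\psi(0)=0$.

If a curve satisfies $\mu_r\leq M\mm$ for all $r$, the measure $\ppi$ of Proposition~\ref{prop:lisini} is a test plan, and so are its restrictions to subintervals. Young's inequality then gives, for $f\in W^{1,2}$ and $s<t$,
\begin{equation}\label{eq:plan}
\int_Xf\dd\mu_s-\int_Xf\dd\mu_t\leq\frac12\int_s^t\!\int_X|Df|^2\dd\mu_r\dd r+\frac12\int_s^t|\dot\mu_r|^2\dd r.
\end{equation}

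\subsection{Entropy, Fisher information and heat flow}

For a density $\rho$ we set
$$
\Ent(\rho):=\int_X\rho\log\rho\dd\mm,\qquad\Fi(\rho):=4\int_X|D\sqrt\rho|^2\dd\mm,
$$
with $\Fi(\rho)=\infty$ if $\sqrt\rho\notin W^{1,2}$. Both functionals are $+\infty$ on measures that are not absolutely continuous. The slope is
$$
\slope(\mu):=\limsup_{W_2(\nu,\mu)\to0}\frac{(\Ent(\mu)-\Ent(\nu))^+}{W_2(\mu,\nu)},
$$
and it is $+\infty$ when $\Ent(\mu)=\infty$. If $\mm_c:=Z_c^{-1}e^{-c\,\sfd^2(\cdot,x_0)}\mm$, the nonnegative relative entropy with respect to the probability $\mm_c$ satisfies
\begin{equation}\label{eq:entc}
\Ent(\mu)=\Ent(\mu|\mm_c)-cM_2(\mu)-\log Z_c .
\end{equation}

\begin{lemma}\label{lem:compact}
\begin{itemize}
\item[(a)] On sets where $M_2$ is bounded, $\Ent$ is narrowly lower semicontinuous. The sets $\{M_2\leq E,\ \Ent\leq E\}$ are narrowly compact, and on them narrow convergence implies weak convergence of the densities in $L^1(X,\mm)$.
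\item[(b)] If $M_2(\mu_0)\leq E$, $a\geq0$, $\Ent(\mu)+a\leq E$ and $W_2^2(\mu_0,\mu)\leq2Ta$, then $a$ and $M_2(\mu)$ are bounded by a constant depending only on $E$, $T$ and the space.
\end{itemize}
\end{lemma}
\begin{proof}
The functional $\Ent(\cdot|\mm_c)$ is narrowly lower semicontinuous, and its sublevels are uniformly integrable with respect to $\mm_c$. Since $c$ is arbitrarily small in \eqref{eq:entc}, (a) follows. For (b), combine $a\leq E+\log Z_c+cM_2(\mu)$ with $M_2(\mu)\leq2E+4Ta$ and choose $c=1/(8T)$.
\end{proof}

The heat flow $\Heat_t$ is the gradient flow of $\Ch$ in $L^2(X,\mm)$. We quote the following facts from \cite[Sections 4, 6 and 7]{AGS14}. The estimate on the speed in (d) is Kuwada's lemma, which is proved with the Hopf-Lax formula; see also \cite{GKO,AGS13}.

\begin{theorem}\label{thm:known}
\begin{itemize}
\item[(a)] $\Fi$ is convex and sequentially lower semicontinuous for the weak topology of $L^1(X,\mm)$.
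\item[(b)] $\Fi\leq\slope^2$ on $\PP$.
\item[(c)] $\Heat_t$ is a contraction for the $L^1$ norm on $L^1\cap L^2$. It maps densities bounded by $M$ to densities bounded by $M$.
\item[(d)] If $\rho$ is a bounded density, then $\mu_t:=\Heat_t\rho\,\mm$ is a curve in $\PP$ and
$$
\Ent(\mu_T)=\Ent(\mu_0)-\int_0^T\Fi(\mu_t)\dd t\quad\forall T\geq0,\qquad
|\dot\mu_t|^2\leq\Fi(\mu_t)\quad\text{for a.e.\ }t.
$$
\end{itemize}
\end{theorem}

There is no difficulty at $t=0$ in (d). Indeed, on densities bounded by $M$ with bounded second moments the entropy is $L^1$-continuous, by Lemma~\ref{lem:compact}(a) and Fatou's lemma applied to $\rho\log(\rho/M)\leq0$. By (c), $\Heat_t$ extends to all densities, and $t\mapsto\Heat_t\rho$ is continuous in $L^1(X,\mm)$.

\section{Entropy dissipation along curves of measures}\label{sec:dissipation}

For a curve $\mu=(\mu_t)$ in $\PP$ we put
$$
\Act_T(\mu):=\frac12\int_0^T\bigl(|\dot\mu_t|^2+\Fi(\mu_t)\bigr)\dd t .
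$$
This section concerns the dissipation inequality
\begin{equation}\label{eq:EDI}
\Ent(\mu_T)+\Act_T(\mu)\leq\Ent(\mu_0)<\infty\qquad\forall T\geq0
\end{equation}
and the opposite one
\begin{equation}\label{eq:chain}
\Ent(\mu_0)\leq\Ent(\mu_T)+\Act_T(\mu)\qquad\text{for a.e.\ }T>0 .
\end{equation}
The arguments follow the lines of \cite{Gigli,AGS14,AGS13}. We give them in the form that we need.

\begin{lemma}\label{lem:heatEDI}
If $\rho$ is a density with finite entropy, then $\Heat_t\rho\,\mm$ is a curve satisfying \eqref{eq:EDI}.
\end{lemma}
\begin{proof}
For bounded $\rho$ this follows from Theorem~\ref{thm:known}(d). In general let $\rho^n$ be $\min\{\rho,n\}$, normalized to have mass one, and let $\mu^n_t:=\Heat_t\rho^n\,\mm$. Then $\Ent(\rho^n)\to\Ent(\rho)$, and $\Heat_t\rho^n\to\Heat_t\rho$ in $L^1$. Since $W_2^2(\mu_0^n,\mu_T^n)\leq2T\Act_T(\mu^n)$, Lemma~\ref{lem:compact}(b) bounds $\Act_T(\mu^n)$ and $M_2(\mu^n_T)$ locally uniformly in $T$. Any weak limit in $L^2_{\rm loc}$ of the speeds $|\dot\mu^n_t|$ dominates the speed of the limit curve. We conclude by the lower semicontinuity of $\Ent$ and $\Fi$ and by Fatou's lemma.
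\end{proof}

\begin{lemma}[Uniqueness]\label{lem:unique}
Let $\mu^1,\mu^2$ satisfy \eqref{eq:EDI} with the same initial measure. If $\bar\mu:=(\mu^1+\mu^2)/2$ satisfies \eqref{eq:chain}, then $\mu^1=\mu^2$.
\end{lemma}
\begin{proof}
The convexity of $W_2^2$ and $\Fi$ gives $2\Act_T(\bar\mu)\leq\Act_T(\mu^1)+\Act_T(\mu^2)$. Hence $2\Ent(\bar\mu_T)\geq\Ent(\mu^1_T)+\Ent(\mu^2_T)$ for a.e.\ $T$. The entropy is strictly convex, so $\mu_T^1=\mu_T^2$ for a.e.\ $T$, and then for all $T$ by continuity.
\end{proof}

We shall obtain \eqref{eq:chain} twice, each time from the following elementary fact.

\begin{lemma}\label{lem:average}
Let $\varphi:[0,\infty)\to(-\infty,\infty]$ be locally integrable and lower semicontinuous, let $a,b,B\in L^1_{\rm loc}([0,\infty))$, and set
$$
D_h(s):=\frac1h\Bigl(\varphi(s)-\varphi(s+h)-\int_s^{s+h}a(r)\dd r\Bigr).
$$
Assume that for a.e.\ $s$ we have $\sup_{0<h\leq h_0}D_h(s)\leq B(s)$ and $\limsup_{h\downarrow0}D_h(s)\leq b(s)$. Then $\varphi(0)\leq\varphi(T)+\int_0^T(a+b)\dd s$ at every Lebesgue point $T>0$ of $\varphi$.
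\end{lemma}
\begin{proof}
Fatou's lemma gives $\limsup_h\int_0^TD_h\dd s\leq\int_0^Tb\dd s$. On the other hand
$$
\int_0^TD_h\dd s=\frac1h\int_0^h\varphi\dd s-\frac1h\int_T^{T+h}\varphi\dd s-\int_0^Ta\dd s+o(1),
$$
and the lower limit of the first term is at least $\varphi(0)$.
\end{proof}

\begin{proposition}[Bounded densities]\label{prop:bounded}
Let $\mu_t=\rho_t\mm$ be a curve with $\rho_t\leq M$ and $\Act_T(\mu)<\infty$ for all $t,T$. Then \eqref{eq:chain} holds. If the curve also satisfies \eqref{eq:EDI}, then $\rho_t=\Heat_t\rho_0$ and equality holds in \eqref{eq:EDI} for every $T$.
\end{proposition}
\begin{proof}
Fix $\eps>0$, let $\Phi_\eps(z):=(z+\eps)\log(1+z/\eps)-z$ and $\varphi_\eps(t):=\int\Phi_\eps(\rho_t)\dd\mm$. The function $\Phi_\eps$ is convex with $0\leq\Phi_\eps(z)\leq z^2/(2\eps)$, and $t\mapsto\rho_t$ is weakly continuous in $L^1$ by Lemma~\ref{lem:compact}. So $\varphi_\eps$ is bounded and lower semicontinuous.

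Let $s$ be such that $u:=\sqrt{\rho_s}\in W^{1,2}$, and let $f:=\Phi_\eps'(\rho_s)=\log(1+u^2/\eps)$. Then $f\in W^{1,2}$ and $|Df|\leq2u|Du|/(u^2+\eps)$, whence
$$
|Df|^2\leq\frac{|Du|^2}{\eps},\qquad|Df|^2\rho_s\leq4|Du|^2 .
$$
The convexity of $\Phi_\eps$ and \eqref{eq:plan} give
$$
\varphi_\eps(s)-\varphi_\eps(s+h)-\frac12\int_s^{s+h}|\dot\mu_r|^2\dd r\leq\frac12\int_s^{s+h}\!\int_X|Df|^2\rho_r\dd\mm\dd r .
$$
After division by $h$, the right hand side is at most $M\Fi(\mu_s)/(8\eps)$. As $h\downarrow0$ it tends to $\frac12\int|Df|^2\rho_s\dd\mm\leq\frac12\Fi(\mu_s)$, because $\rho_r\to\rho_s$ weakly$^*$ in $L^\infty$. By Lemma~\ref{lem:average}, $\varphi_\eps(0)\leq\varphi_\eps(T)+\Act_T(\mu)$ for a.e.\ $T$. Now
$$
\varphi_\eps(t)+1+\log\eps=\int_X\rho_t\log(\rho_t+\eps)\dd\mm+\int_X\eps\log(1+\rho_t/\eps)\dd\mm
$$
tends to $\Ent(\mu_t)$ as $\eps\downarrow0$, by monotone and dominated convergence. Letting $\eps\downarrow0$ along a sequence we get \eqref{eq:chain}.

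If \eqref{eq:EDI} holds, we apply what we have just proved to the mean of $\rho_t$ and $\Heat_t\rho_0$. Lemmas~\ref{lem:heatEDI} and~\ref{lem:unique} show that the two curves coincide. Equality in \eqref{eq:EDI} holds for a.e.\ $T$, and hence for all $T$, since $T\mapsto\Ent(\Heat_T\rho_0)$ is continuous by Theorem~\ref{thm:known}(d).
\end{proof}

\section{Some properties of the minimizing movement scheme}\label{sec:scheme}

By \eqref{eq:entc} and Lemma~\ref{lem:compact}, problem \eqref{eq:JKO} has a solution for all $\mu\in\PP$ and $\tau>0$. It is unique by strict convexity, and it has finite entropy. We regard $J_\tau$ as a map from densities to densities.

In Euclidean domains the maximum principle below goes back to \cite{Otto,Agueh}, and the $L^1$ contraction was proved in \cite{JKT}. In our setting optimal maps need not exist, so we argue by exchanging pieces of optimal plans. We write $e(z):=z\log z$ and fix finite Borel representatives of all densities.

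\begin{proposition}[Maximum principle]\label{prop:max}
If $\rho\leq M$, then $J_\tau\rho\leq M$.
\end{proposition}
\begin{proof}
Let $\sigma:=J_\tau\rho$, let $\ggamma$ be an optimal plan from $\rho\mm$ to $\sigma\mm$, and let $A:=\{\sigma>M\}$. We claim that $\ggamma(A^c\times A)=0$.

If not, for some $\delta>0$ the restriction $\ttheta$ of $\ggamma$ to $A^c\times\{\sigma\geq M+\delta\}$ has mass $\kappa>0$. Its marginals are $\alpha_0\mm$ and $\alpha_1\mm$, with $\alpha_0\leq M$ and $\alpha_1\leq\sigma$. For small $\eps>0$, remove $\eps\ttheta$ from $\ggamma$ and put the measure $\eps\alpha_0\mm$ on the diagonal. The first marginal is unchanged and the cost does not increase. The second marginal has density $\sigma':=\sigma+\eps\alpha_0-\eps\alpha_1$. We have $\sigma'\leq(1+\eps)M$ where $\alpha_0>0$, and $\sigma'\geq(1-\eps)(M+\delta)$ where $\alpha_1>0$. So by convexity of $e$
$$
\Ent(\sigma')-\Ent(\sigma)\leq\eps\kappa\log\frac{(1+\eps)M}{(1-\eps)(M+\delta)}<0,
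$$
which contradicts minimality.

Therefore $\int_A\sigma\dd\mm=\ggamma(A\times A)\leq\int_A\rho\dd\mm\leq M\mm(A)$. Since $\mm(A)<\infty$, this forces $\mm(A)=0$.
\end{proof}

\begin{proposition}[Contraction]\label{prop:contraction}
For all densities $\rho_1,\rho_2$ we have $\|J_\tau\rho_1-J_\tau\rho_2\|_1\leq\|\rho_1-\rho_2\|_1$.
\end{proposition}
\begin{proof}
Let $\sigma_i:=J_\tau\rho_i$, and disintegrate optimal plans from $\rho_i\mm$ to $\sigma_i\mm$ as $\ggamma_i=\rho_i(x)\mm({\rm d}x)P_i(x,{\rm d}y)$. Set $r:=\min\{\rho_1,\rho_2\}$, $A:=\{\sigma_1>\sigma_2\}$ and
$$
\Theta:=r(x)\mm({\rm d}x)P_1(x,{\rm d}y_1)P_2(x,{\rm d}y_2).
$$
We claim that
\begin{equation}\label{eq:claim}
\Theta(X\times A\times A^c)=0.
\end{equation}
Otherwise there is $\delta\in(0,1)$ such that, with $A_\delta:=\{\sigma_2+\delta\leq\sigma_1\leq1/\delta\}$, the restriction of $\Theta$ to $X\times A_\delta\times A^c$ has mass $\kappa>0$. Let $\ttheta_i\leq\ggamma_i$ be its $(x,y_i)$-marginal and $\alpha_i\mm\leq\sigma_i\mm$ its $y_i$-marginal. For $0<\eps\leq\delta^2/4$ consider the plans
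$$
\ggamma_1+\eps(\ttheta_2-\ttheta_1),\qquad\ggamma_2+\eps(\ttheta_1-\ttheta_2).
$$
Their first marginals and the sum of their costs are those of $\ggamma_1,\ggamma_2$. Their second marginals have densities $\sigma_1':=\sigma_1+\eps(\alpha_2-\alpha_1)$ and $\sigma_2':=\sigma_2+\eps(\alpha_1-\alpha_2)$. We estimate $\Delta:=e(\sigma_1')+e(\sigma_2')-e(\sigma_1)-e(\sigma_2)$, which vanishes outside $A_\delta\cup A^c$.

On $A_\delta$ we have $\alpha_2=0$ and $h:=\eps\alpha_1\leq\delta/4$, so that
$$
\Delta=\int_0^h\log\Bigl(1-\frac{\sigma_1-\sigma_2-2k}{\sigma_1-k}\Bigr)\dd k\leq-\frac{\delta^2}{2}\,\eps\alpha_1 .
$$
On $A^c$ we have $\alpha_1=0$, $\sigma_1\leq\sigma_2$ and $h:=\eps\alpha_2\leq\eps\sigma_2$. Convexity of $e$ and the inequality $\log(1+z)\leq z$ give
$$
\Delta\leq e(\sigma_2+h)+e(\sigma_2-h)-2e(\sigma_2)\leq2\eps^2\sigma_2 .
$$
Hence $\int\Delta\dd\mm\leq-\eps\delta^2\kappa/2+2\eps^2$, which is negative for small $\eps$. This contradicts the minimality of one of the $\sigma_i$ and proves \eqref{eq:claim}.

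By \eqref{eq:claim}, $\int rP_1(\cdot,A)\dd\mm\leq\int rP_2(\cdot,A)\dd\mm$. It follows that
$$
\int_A(\sigma_1-\sigma_2)\dd\mm=\int_X\bigl(\rho_1P_1(\cdot,A)-\rho_2P_2(\cdot,A)\bigr)\dd\mm\leq\int_X(\rho_1-r)\dd\mm .
$$
All four densities have mass one, so this is the stated inequality.
\end{proof}

Finally we recall De Giorgi's variational interpolation \cite[Lemmas 3.1.2, 3.1.3 and Theorem 3.1.4]{AGS08}. If $\Ent(\mu)<\infty$, then $s\mapsto W_2(\mu,J_s\mu)$ is nondecreasing, $\slope(J_s\mu)\leq W_2(\mu,J_s\mu)/s$, and
\begin{equation}\label{eq:DeGiorgi}
\Ent(J_\tau\mu)+\frac{W_2^2(\mu,J_\tau\mu)}{2\tau}+\int_0^\tau\frac{W_2^2(\mu,J_s\mu)}{2s^2}\dd s=\Ent(\mu).
\end{equation}

\section{Hopf-Lax formula and slope of the entropy}\label{sec:hopflax}

In this section we make two further assumptions. Write $V(x,r):=\mm(B_r(x))$ and
$$
E_r(f):=\int_X\frac1{V(x,r)}\int_{B_r(x)}|f(x)-f(z)|^2\dd\mm(z)\dd\mm(x).
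$$
We assume that there are constants $C_0,N\geq1$, $\kappa\geq0$ and $r_0>0$ such that
\begin{align}
\tag{D}\label{eq:D}V(x,r')&\leq C_0(r'/r)^Ne^{\kappa r'}V(x,r)&&\text{for all $x\in X$ and $0<r\leq r'$,}\\
\tag{P}\label{eq:P}E_r(f)&\leq C_0r^2\int_X\Lip_a(f,\cdot)^2\dd\mm&&\text{for $r\leq r_0$ and $f$ Lipschitz with bounded support.}
\end{align}
Condition \eqref{eq:D} implies \eqref{eq:growth}, and it holds with $\kappa=0$ for doubling measures. Condition \eqref{eq:P} is an integrated form of the Poincar\'e inequality, see Section~\ref{sec:examples}. The letter $C$ will denote constants depending only on $C_0,N,\kappa,r_0$. We fix $s_0\in(0,1]$ with $\kappa s_0\leq1/8$.

Our goal is to estimate, for $\mu$ with finite entropy,
\begin{equation}\label{eq:Ft}
F_t(\mu):=\frac1t\sup_{\nu\in\PP}\Bigl(\Ent(\mu)-\Ent(\nu)-\frac{W_2^2(\mu,\nu)}{2t}\Bigr).
\end{equation}

\subsection{A dual bound}

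Let $Q_tg(x):=\inf_y\{g(y)+\sfd^2(x,y)/(2t)\}$ be the Hopf-Lax semigroup. The next lemma combines the easy half of Kantorovich duality with the dual formula for the entropy, as in \cite{BGL}. It does not use \eqref{eq:D} or \eqref{eq:P}.

\begin{lemma}\label{lem:dual}
Let $\mu=\rho\mm\in\PP$ and let $g$ be Lipschitz with $e^g\in L^1(X,\mm)$. Assume that
$$
H:=\int_X\bigl(\rho\log\rho-\rho g-\rho+e^g\bigr)\dd\mm<\infty
$$
(the integrand is nonnegative). Then $\Ent(\mu)<\infty$ and $tF_t(\mu)\leq H+\int(g-Q_tg)\dd\mu$.
\end{lemma}
\begin{proof}
We have $\Ent(\mu)=H+\int g\dd\mu+1-\int e^g\dd\mm$. Applied to $\nu$, the same formula gives $\Ent(\nu)\geq\int g\dd\nu+1-\int e^g\dd\mm$. Integrating $Q_tg(x)\leq g(y)+\sfd^2(x,y)/(2t)$ against an optimal plan gives $\int Q_tg\dd\mu\leq\int g\dd\nu+W_2^2(\mu,\nu)/(2t)$. The three relations yield the claim.
\end{proof}

\subsection{Exponential averages}

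For $0<s\leq s_0$ let
$$
Z(x,s):=\int_Xe^{-\sfd(x,z)/s}\dd\mm(z),\qquad k_s(x,z):=\frac{e^{-\sfd(x,z)/s}}{Z(x,s)} .
$$
Summing over annuli, \eqref{eq:D} gives $e^{-1}V(x,s)\leq Z(x,s)\leq CV(x,s)$. For $b\in L^2(X,\mm)$ we consider the local mean and the local variance
$$
b_s(x):=\int_Xb(z)k_s(x,z)\dd\mm(z),\qquad\omega_s(x)^2:=\int_X|b(z)-b_s(x)|^2k_s(x,z)\dd\mm(z).
$$
Notice that $\omega_s$ either vanishes nowhere or vanishes identically, the latter only when $b$ is constant. In (c) below we sum over dyadic scales, in the spirit of \cite{BCLS}.

\begin{lemma}\label{lem:kernel}
Let $b\in W^{1,2}$ and $0<s\leq s_0$.
\begin{itemize}
\item[(a)] If $\delta:=\sfd(x,y)/s$, then $\omega_s(y)\leq e^\delta\omega_s(x)$ and $|b_s(y)-b_s(x)|\leq(e^{2\delta}-1)\omega_s(x)$.
\item[(b)] $\|b-b_s\|_2^2+\|\omega_s\|_2^2\leq Cs^2\|b\|_{1,2}^2$.
\item[(c)] If $\zeta$ is a positive Borel function with $\zeta\geq\omega_s$, then
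$$
\int_X|b-b_s|^2\log\Bigl(2+\frac{|b-b_s|}{\zeta}\Bigr)\dd\mm\leq Cs^2\|b\|_{1,2}^2 .
$$
\end{itemize}
\end{lemma}
\begin{proof}
(a) We have $e^{-2\delta}\leq k_s(y,\cdot)/k_s(x,\cdot)\leq e^{2\delta}$. Therefore $\omega_s(y)^2\leq\int|b-b_s(x)|^2k_s(y,\cdot)\dd\mm\leq e^{2\delta}\omega_s(x)^2$. The second inequality follows by applying Cauchy--Schwarz to
$$
b_s(y)-b_s(x)=\int_X(b-b_s(x))\bigl(k_s(y,\cdot)-k_s(x,\cdot)\bigr)\dd\mm .
$$

(b) If $z\in B_r(x)$, then $V(z,r)\leq V(x,2r)\leq Ce^{2\kappa r}V(x,r)$, so $E_r(b)\leq Ce^{2\kappa r}\|b\|_2^2$. In particular $E_r$ is continuous in $L^2$, and \eqref{eq:P} extends to $W^{1,2}$ by Theorem~\ref{thm:weak}. Using \eqref{eq:P} for $r\leq r_0$ and the trivial bound for $r>r_0$ we get
$$
E_r(b)\leq Cr^2e^{2\kappa r}\|b\|_{1,2}^2\qquad\forall r>0.
$$
By \eqref{eq:D} we also have $k_s(x,\cdot)\leq C\sum_{j\geq1}j^Ne^{-7j/8}\,\mathbf 1_{B_{js}(x)}/V(x,js)$. Hence the left hand side of (b), which equals $\iint|b(x)-b(z)|^2k_s(x,z)\dd\mm\dd\mm$, is at most
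$$
C\sum_{j\geq1}j^Ne^{-7j/8}E_{js}(b)\leq Cs^2\|b\|_{1,2}^2\sum_{j\geq1}j^{N+2}e^{-5j/8}.
$$

(c) Let $s_j:=2^{-j}s$ for $j\geq1$. By \eqref{eq:D}, $k_{s_j}\leq A^22^{jN}k_s$ for some constant $A\geq1$. So by Jensen's inequality $|b_{s_j}-b_s|\leq A2^{jN/2}\omega_s$. On the set $S_j:=\{|b-b_s|\geq2A2^{jN/2}\zeta\}$ we thus have $|b-b_s|\leq2|b-b_{s_j}|$, and (b) at scale $s_j$ gives
$$
\int_{S_j}|b-b_s|^2\dd\mm\leq C4^{-j}s^2\|b\|_{1,2}^2 .
$$
It remains to observe that $\log(2+|b-b_s|/\zeta)\leq C(1+\sum_{j\geq1}\mathbf 1_{S_j})$.
\end{proof}

We need density of Lipschitz functions in norm, and not only in energy. This follows from reflexivity, which is known in doubling spaces \cite{Cheeger,ACDM}. The short argument below is close to the one in \cite{AHM}.

\begin{lemma}\label{lem:norm}
For every $u\in W^{1,2}$ there are Lipschitz functions $w_n$ with bounded support and functions $g_n\geq\Lip_a(w_n,\cdot)$ such that $\|u-w_n\|_{1,2}\to0$ and $g_n\to|Du|$ in $L^2(X,\mm)$.
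\end{lemma}
\begin{proof}
Let $b\in W^{1,2}$. By Lemma~\ref{lem:kernel}(a), $b_s$ is locally Lipschitz with slope at most $2\omega_s/s$, so this function is an upper gradient of $b_s$. Since $b_s\to b$ in $L^2$, Theorem~\ref{thm:weak} and the lower semicontinuity of $\Ch$ give $\||Db|\|_2\leq2\liminf_{s\downarrow0}\|\omega_s\|_2/s$. Now $b\mapsto\|b\|_2^2+s^{-2}\|\omega_s\|_2^2$ is a quadratic form. By the previous inequality and Lemma~\ref{lem:kernel}(b), its limit along an ultrafilter converging to $s=0$ is equivalent to $\|b\|_{1,2}^2$. Hence $W^{1,2}$ is reflexive.

The approximating sequence of Theorem~\ref{thm:weak} therefore converges to $u$ weakly in $W^{1,2}$. By Mazur's lemma, suitable convex combinations $w_n$ of its tails converge in norm. We take as $g_n$ the same combinations of the asymptotic Lipschitz constants.
\end{proof}

\subsection{The main estimate}

\begin{proposition}\label{prop:main}
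Assume \eqref{eq:D} and \eqref{eq:P}, and let $\mu\in\PP$ satisfy $\Fi(\mu)<\infty$. Then $\Ent(\mu)<\infty$ and
\begin{equation}\label{eq:main}
\sup_{0<t\leq s_0^2}F_t(\mu)\leq C\bigl(1+\Fi(\mu)\bigr),\qquad\limsup_{t\downarrow0}F_t(\mu)\leq\frac12\Fi(\mu).
\end{equation}
\end{proposition}
\begin{proof}
Write $\mu=u^2\mm$ with $u\geq0$, $u\in W^{1,2}$. If $u$ is constant, then $\mu$ minimizes the entropy and $F_t(\mu)=0$. So we assume that it is not. Fix a Lipschitz function $w$ with bounded support $S$, possibly $w=0$, and put
$$
b:=u-w,\qquad\eta:=\|b\|_{1,2},\qquad\ell:=\Lip_a(w,\cdot).
$$
Let $s:=\sqrt t\leq s_0$, and let $b_s,\omega_s$ be associated with $b$ as above. For two points $x,y$ we always write $\delta:=\sfd(x,y)/s$, so that $\sfd^2(x,y)/(2t)=\delta^2/2$.

\smallskip\noindent\emph{Step 1: choice of $g$.} Define
$$
\lambda_s(x):=\sup_{y\neq z}\frac{|w(y)-w(z)|}{\sfd(y,z)}\exp\Bigl(-\frac{\sfd(x,y)+\sfd(x,z)}{2s}\Bigr).
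$$
Then $\lambda_s(y)\leq e^\delta\lambda_s(x)$. Taking $z=x$ we see that $|w(y)-w(x)|\leq(e^{2\delta}-1)s\lambda_s(x)$. Moreover $\lambda_s\leq\Lip(w)e^{-\sfd(\cdot,S)/(2s)}$, so $\lambda_s\in L^2$, and as $s\downarrow0$ the functions $\lambda_s$ decrease to a limit not larger than $\ell$. We set
$$
v:=w+b_s,\qquad\beta:=u-v=b-b_s,\qquad\zeta:=\omega_s+s\lambda_s,
$$
$$
R:=\sqrt{v^2+\zeta^2},\qquad g:=2\log R .
$$
The function $\zeta$ is positive, since otherwise $b$ and $w$ would both be constant. Also $e^g=R^2$ is integrable. Lemma~\ref{lem:kernel} gives
\begin{equation}\label{eq:small}
\int_X\omega_s^2\dd\mm+\int_X\beta^2\log\bigl(2+|\beta|/\zeta\bigr)\dd\mm\leq Cs^2\eta^2,
\end{equation}
as well as
\begin{equation}\label{eq:regv}
e^{-\delta}\zeta(x)\leq\zeta(y)\leq e^\delta\zeta(x),\qquad|v(y)-v(x)|\leq(e^{2\delta}-1)\zeta(x).
\end{equation}
Consequently
\begin{equation}\label{eq:regR}
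|R(y)-R(x)|\leq2(e^{2\delta}-1)\zeta(x).
\end{equation}
Since $\zeta\leq R$, we get $R(y)\leq e^{4\delta}R(x)$, that is, $g$ is $(8/s)$-Lipschitz. In particular $g(x)-g(y)-\delta^2/2\leq0$ for $\delta\geq16$, and so
\begin{equation}\label{eq:HL}
g(x)-Q_tg(x)=\sup_{y:\ \delta\leq16}\Bigl(2\log\frac{R(x)}{R(y)}-\frac{\delta^2}2\Bigr).
\end{equation}

\smallskip\noindent\emph{Step 2: the uniform bound.} For $\delta\leq16$, \eqref{eq:regR} and $R(y)\geq e^{-64}R(x)$ give $\log(R(x)/R(y))\leq C\delta\zeta(x)/R(x)$. So $g-Q_tg\leq C\zeta^2/R^2$ by \eqref{eq:HL}. As $u\leq R+|\beta|$ and $\zeta\leq R$, we obtain
\begin{equation}\label{eq:first}
u^2(g-Q_tg)\leq C(\zeta^2+\beta^2).
\end{equation}

Next we bound the integrand $h:=u^2\log(u^2/R^2)-u^2+R^2$ of $H$ in Lemma~\ref{lem:dual}. For $q\geq0$ one has $q^2\log q^2-q^2+1\leq C(q-1)^2(1+\log^+q)$. We apply this with $q=u/R\leq1+|\beta|/\zeta$. Since $u\geq0$,
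$$
|u-R|\leq\bigl|u-|v|\bigr|+R-|v|\leq|\beta|+\frac{\zeta^2}R .
$$
Hence $h\leq C(\beta^2+\zeta^4/R^2)\log(2+|\beta|/\zeta)$. Moreover
$$
\frac{\zeta^4}{R^2}\log\Bigl(2+\frac{|\beta|}\zeta\Bigr)\leq\frac{\zeta^4}{R^2}+|\beta|\frac{\zeta^2}R\leq2\frac{\zeta^4}{R^2}+\beta^2 .
$$
Together with \eqref{eq:small} this yields
\begin{equation}\label{eq:second}
H\leq Cs^2\eta^2+C\int_X\frac{\zeta^4}{R^2}\dd\mm .
\end{equation}
Choose now $w=0$, so that $\zeta=\omega_s$ and $\eta^2=1+\Fi(\mu)/4$. Lemma~\ref{lem:dual}, with \eqref{eq:small}, \eqref{eq:first} and \eqref{eq:second}, shows that $\Ent(\mu)<\infty$ and proves the first inequality in \eqref{eq:main}.

\smallskip\noindent\emph{Step 3: the sharp bound.} We return to a general $w$. Fix a small $\eps>0$ and let $Y_s:=\{\zeta+|\beta|>\eps R\}$. Put $\Lambda_s(x):=\Lip(w,B_{17s}(x))$, so that $\Lambda_s\to\ell$ in $L^2$ as $s\downarrow0$.

Let $x\notin Y_s$ and $\delta\leq16$. By convexity of the Euclidean norm, \eqref{eq:regv} and Lemma~\ref{lem:kernel}(a),
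\begin{align*}
R(x)-R(y)&\leq\frac{v(x)(v(x)-v(y))+\zeta(x)(\zeta(x)-\zeta(y))}{R(x)}\\
&\leq|v(x)-v(y)|+\delta\,\frac{\zeta(x)^2}{R(x)}\leq\delta\,a_s(x),
\end{align*}
where $a_s:=s\Lambda_s+C\omega_s+\eps\zeta$. We also have $R(y)\geq(1-C\eps)R(x)$ by \eqref{eq:regR}, and $u(x)\leq(1+\eps)R(x)$. Thus $\log(R(x)/R(y))\leq\delta a_s(x)/((1-C\eps)R(x))$. Maximizing over $\delta$ in \eqref{eq:HL} we find
$$
u^2(g-Q_tg)\leq2(1+C\eps)a_s^2\qquad\text{on }X\setminus Y_s .
$$
On $Y_s$ we use \eqref{eq:first}. In \eqref{eq:second} we bound $\zeta^4/R^2$ by $\eps^2\zeta^2$ outside $Y_s$ and by $\zeta^2$ on $Y_s$. Lemma~\ref{lem:dual} and \eqref{eq:small} then give
\begin{equation}\label{eq:sum}
F_t(\mu)\leq2(1+C\eps)\Bigl\|\frac{a_s}s\Bigr\|_2^2+C\eps^2\Bigl\|\frac\zeta s\Bigr\|_2^2+C\int_{Y_s}\lambda_s^2\dd\mm+C\eta^2 .
\end{equation}

We let $s\downarrow0$. By \eqref{eq:small},
$$
\limsup_{s\downarrow0}\Bigl\|\frac\zeta s\Bigr\|_2\leq\|\ell\|_2+C\eta,\qquad
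\limsup_{s\downarrow0}\Bigl\|\frac{a_s}s\Bigr\|_2\leq(1+\eps)(\|\ell\|_2+C\eta).
$$
Since $R\geq u-|\beta|$, the set $Y_s$ is contained in $\{\zeta+|\beta|>\eps u/2\}$, and $\zeta+|\beta|\to0$ in $L^2$. Hence $\mathbf 1_{Y_s}\to0$ locally in measure on $\{u>0\}$. By dominated convergence,
$$
\limsup_{s\downarrow0}\int_{Y_s}\lambda_s^2\dd\mm\leq\int_{\{u=0\}}\ell^2\dd\mm .
$$
Letting first $s\downarrow0$ and then $\eps\downarrow0$ in \eqref{eq:sum}, we arrive at
$$
\limsup_{t\downarrow0}F_t(\mu)\leq2\bigl(\|\ell\|_2+C\eta\bigr)^2+C\int_{\{u=0\}}\ell^2\dd\mm+C\eta^2 .
$$
Finally we take $w=w_n$ from Lemma~\ref{lem:norm} and bound $\ell$ by $g_n$. Then $\eta\to0$, $g_n\to|Du|$ in $L^2$, and $|Du|=0$ a.e.\ on $\{u=0\}$. In the limit the right hand side becomes $2\int|Du|^2\dd\mm=\frac12\Fi(\mu)$.
\end{proof}

\section{Equivalence of gradient flows}\label{sec:main}

We begin with minimizing movements. Here only the standing assumption \eqref{eq:growth} is in force.

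\begin{theorem}[Convergence of the scheme]\label{thm:JKO}
Let $(X,\sfd)$ be complete and separable and let $\mm$ satisfy \eqref{eq:growth}. Then \eqref{eq:introconv} holds for every density $\rho$ and every $T>0$.
\end{theorem}
\begin{proof}
Bounded densities are dense in $L^1$ among all densities. Both $\Heat_t$ and, by Proposition~\ref{prop:contraction}, all iterates of $J_\tau$ are $L^1$ contractions. So we may assume that $\rho\leq M$.

Let $\mu_0:=\rho\mm$, $\tau\leq1$ and $\mu^\tau_t:=J_\tau^{\lceil t/\tau\rceil}\mu_0$. For $t=k\tau+s$, with $k\geq0$ an integer and $0<s\leq\tau$, define
$$
\tilde\mu^\tau_t:=J_s\mu^\tau_{k\tau},\qquad
v_\tau(t):=\frac{W_2(\mu^\tau_{k\tau},\mu^\tau_{(k+1)\tau})}\tau,\qquad
G_\tau(t):=\frac{W_2(\mu^\tau_{k\tau},\tilde\mu^\tau_t)}s .
$$
By Proposition~\ref{prop:max} all these measures have densities bounded by $M$. By Theorem~\ref{thm:known}(b) and the properties recalled before \eqref{eq:DeGiorgi},
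$$
\Fi(\tilde\mu^\tau_t)\leq G_\tau(t)^2,\qquad W_2(\tilde\mu_t^\tau,\mu_t^\tau)\leq2\tau v_\tau(t).
$$
Summing \eqref{eq:DeGiorgi} over the steps we obtain
\begin{equation}\label{eq:discrete}
\Ent(\mu^\tau_t)+\frac12\int_0^{\tau\lceil t/\tau\rceil}\bigl(v_\tau^2+G_\tau^2\bigr)\dd r\leq\Ent(\mu_0).
\end{equation}
By Lemma~\ref{lem:compact}(b), $M_2(\mu_t^\tau)$ and $\int_0^tv_\tau^2\dd r$ are bounded for $t$ in bounded intervals, uniformly in $\tau$. On such intervals we therefore have $W_2(\mu_s^\tau,\mu_t^\tau)\leq C'\sqrt{|t-s|+\tau}$ and $W_2(\tilde\mu_t^\tau,\mu_t^\tau)\leq C'\sqrt\tau$, with $C'$ independent of $\tau$.

Let $\tau_n\downarrow0$. By Lemma~\ref{lem:compact}(a) and a diagonal argument we can pass to a subsequence with the following properties: $v_{\tau_n}$ converges weakly in $L^2_{\rm loc}$ to some $v$, and there are measures $\mu_t=\rho_t\mm$, with $\rho_t\leq M$, such that $\mu^{\tau_n}_{t_n}$ and $\tilde\mu_t^{\tau_n}$ converge to $\mu_t$ weakly in $L^1$ whenever $t_n\to t$. Then $(\mu_t)$ is a curve starting from $\mu_0$ with $|\dot\mu_t|\leq v(t)$. By Theorem~\ref{thm:known}(a), $\Fi(\mu_t)\leq\liminf_nG_{\tau_n}(t)^2$. So \eqref{eq:discrete} and Fatou's lemma give
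\begin{equation}\label{eq:limit}
\limsup_{n\to\infty}\Ent(\mu^{\tau_n}_{t_n})+\Act_t(\mu)\leq\Ent(\mu_0)\qquad\text{whenever }t_n\to t .
\end{equation}
By lower semicontinuity of the entropy, $(\mu_t)$ satisfies \eqref{eq:EDI}. Proposition~\ref{prop:bounded} shows that $\rho_t=\Heat_t\rho$ and that $\Ent(\mu_0)-\Act_t(\mu)=\Ent(\mu_t)$ for all $t$.

Let $\sigma_n$ be the density of $\mu^{\tau_n}_{t_n}$. We now know from \eqref{eq:limit} that $\limsup_n\Ent(\sigma_n)\leq\Ent(\rho_t)$. Pinsker's inequality gives
$$
\frac18\|\sigma_n-\rho_t\|_1^2\leq\frac12\Ent(\sigma_n)+\frac12\Ent(\rho_t)-\Ent\Bigl(\frac{\sigma_n+\rho_t}2\Bigr),
$$
and the right hand side has nonpositive upper limit, again by lower semicontinuity. Hence $\sigma_n\to\Heat_t\rho$ in $L^1$. The sequences $\tau_n$ and $t_n$ were arbitrary and $t\mapsto\Heat_t\rho$ is continuous in $L^1$, so the convergence is locally uniform in time.
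\end{proof}

We turn to the slope.

\begin{theorem}[Slope and Fisher information]\label{thm:slope}
Assume \eqref{eq:D} and \eqref{eq:P}. Then
$$
\slope^2(\mu)=\Fi(\mu)\qquad\forall\mu\in\PP .
$$
In addition, for all $\mu,\nu\in\PP$ and $0<t\leq s_0^2$,
\begin{equation}\label{eq:HWI}
\Ent(\mu)\leq\Ent(\nu)+\frac{W_2^2(\mu,\nu)}{2t}+Ct\bigl(1+\Fi(\mu)\bigr).
\end{equation}
\end{theorem}
\begin{proof}
Inequality \eqref{eq:HWI} is the first estimate in \eqref{eq:main}. By Theorem~\ref{thm:known}(b) it remains to show that $\slope^2(\mu)\leq\Fi(\mu)$ when $\Fi(\mu)<\infty$. Let $0<\lambda<\slope(\mu)$. There are measures $\nu_n$ with $0<W_n:=W_2(\mu,\nu_n)\to0$ and $\Ent(\mu)-\Ent(\nu_n)\geq\lambda W_n$. Using $\nu_n$ in \eqref{eq:Ft} with $t_n:=W_n/\lambda$ we get $F_{t_n}(\mu)\geq\lambda^2/2$. The second estimate in \eqref{eq:main} gives $\lambda^2\leq\Fi(\mu)$.
\end{proof}

Inequality \eqref{eq:HWI} is a form, with a nonsharp constant, of the HWI inequality that Otto and Villani \cite{OttoVillani} derived from a lower Ricci bound. It takes the place of geodesic convexity in the next proof.

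\begin{theorem}[Curves of maximal slope]\label{thm:flows}
Assume \eqref{eq:D} and \eqref{eq:P}, and let $\mu_0=\rho\mm\in\PP$ have finite entropy. Then $\mu_t=\Heat_t\rho\,\mm$ is the unique curve starting from $\mu_0$ that satisfies \eqref{eq:maxslope}. It satisfies \eqref{eq:maxslope} with equality for every $T$.
\end{theorem}
\begin{proof}
We first show that every curve with $\Act_T(\mu)<\infty$ for all $T$ satisfies
\begin{equation}\label{eq:chainall}
\Ent(\mu_0)\leq\Ent(\mu_T)+\Act_T(\mu)\qquad\forall T\geq0 .
\end{equation}
The function $\varphi(t):=\Ent(\mu_t)$ is lower semicontinuous and locally bounded from below. It is locally integrable, by \eqref{eq:HWI} with a fixed $\nu$ of finite entropy. Take $a(t):=\frac12|\dot\mu_t|^2$ in Lemma~\ref{lem:average}. Since $W_2^2(\mu_s,\mu_{s+h})\leq2h\int_s^{s+h}a\dd r$, we have $D_h(s)\leq F_h(\mu_s)$ whenever $\Fi(\mu_s)<\infty$. By \eqref{eq:main} the lemma applies with $B=C(1+\Fi(\mu_s))$ and $b=\frac12\Fi(\mu_s)$. This proves \eqref{eq:chainall} at the Lebesgue points of $\varphi$.

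Now let $T$ be arbitrary. As $t\mapsto\Fi(\mu_t)$ is locally integrable, there are Lebesgue points $T_n\downarrow T$ of $\varphi$ with $(T_n-T)\Fi(\mu_{T_n})\to0$. Applying \eqref{eq:HWI} to $\mu_{T_n}$ and $\mu_T$ with $t=T_n-T$, we get $\limsup_n\varphi(T_n)\leq\varphi(T)$. So \eqref{eq:chainall} holds at $T$.

By Theorem~\ref{thm:slope}, \eqref{eq:maxslope} and \eqref{eq:EDI} are the same condition. The heat flow satisfies it by Lemma~\ref{lem:heatEDI}, with equality by \eqref{eq:chainall}. The mean of two solutions has finite $\Act_T$ and hence satisfies \eqref{eq:chainall}. Uniqueness follows from Lemma~\ref{lem:unique}.
\end{proof}

\section{Further comments and examples}\label{sec:comments}

\subsection{Spaces satisfying (D) and (P)}\label{sec:examples}

Condition \eqref{eq:D} holds for doubling measures and, by chaining balls, for uniformly locally doubling measures on length spaces. Assume in addition the weak Poincar\'e inequality
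\begin{equation}\label{eq:PI}
\int_{B_r(y)}|f-f_{B_r(y)}|^2\dd\mm\leq C_1r^2\int_{B_{\lambda r}(y)}\Lip_a(f,\cdot)^2\dd\mm
\end{equation}
for Lipschitz $f$ and small $r$, where $f_B$ is the mean of $f$ on $B$. If $y,z\in B_r(x)$, then $x,z\in B_{2r}(y)$, and all these balls have comparable measures. Averaging over $y\in B_r(x)$ we thus obtain
$$
E_r(f)\leq C\int_X\frac1{V(y,2r)}\int_{B_{2r}(y)}|f-f_{B_{2r}(y)}|^2\dd\mm\dd\mm(y),
$$
and \eqref{eq:P} follows from \eqref{eq:PI} and Fubini's theorem. For doubling measures, \eqref{eq:PI} is a consequence of the usual weak $(1,2)$-Poincar\'e inequality \cite{HK}.

Theorems~\ref{thm:slope} and~\ref{thm:flows} therefore apply to Carnot groups, to compact sub-Riemannian manifolds with a smooth positive measure, to closures of bounded Lipschitz domains, to compact metric graphs, and to $\R^n$ with an $A_2$ weight. We refer to \cite{HK} for the Poincar\'e inequality in the sub-Riemannian and weighted cases.

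\subsection{The role of the Poincar\'e inequality}

Doubling alone is not enough for these two theorems. Let $X$ be the middle thirds Cantor set with its natural probability measure $\mm$. All continuous paths in $X$ are constant. So $\Ch=0$ by Theorem~\ref{thm:weak}, and all curves in $\PP$ are constant by Proposition~\ref{prop:lisini}. Let $r_k=\pm1$ according to whether the $k$-th ternary digit is $2$ or $0$, and set
$$
\rho:=1+\frac14\sum_{k\geq1}\Bigl(\frac23\Bigr)^kr_k,\qquad
\sigma_n:=1+\frac14\sum_{k=1}^n\Bigl(\frac23\Bigr)^kr_k .
$$
These densities take values in $[\frac12,\frac32]$, and $\sigma_n$ is the conditional expectation of $\rho$ on the intervals of generation $n$. Hence $W_2(\rho\mm,\sigma_n\mm)\leq3^{-n}$, while
$$
\Ent(\rho)-\Ent(\sigma_n)\geq\frac13\|\rho-\sigma_n\|_2^2\geq\frac1{48}\Bigl(\frac49\Bigr)^{n+1}.
$$
Thus $\slope(\rho\mm)=\infty$ and $\Fi(\rho)=0$, and no curve starting from $\rho\mm$ satisfies \eqref{eq:maxslope}. Theorem~\ref{thm:JKO} still applies, and says that the scheme converges to the constant curve.

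\subsection{The role of the contraction property}

For unbounded densities \eqref{eq:EDI} does not single out the heat flow. So Theorem~\ref{thm:JKO} cannot be obtained by merely passing to the limit in \eqref{eq:discrete}. To see this let $X=[0,1]$, let $(q_n)$ enumerate its rational points, and put
$$
\mm:=e^{-U}{\rm d}x,\qquad U(x):=\alpha x+\sum_{n\geq1}2^{-n}|x-q_n|^{-1/2},
$$
where $\alpha\in\{0,1\}$ is chosen so that $K:=\int_0^1(2x-1)U\dd x\neq0$. Each function $|x-q_n|^{-1}$ belongs to $L^2(X,\mm)$, and every nonconstant path gives infinite integral to one of them. Test plans are therefore concentrated on constant paths. It follows that $\Ch=0$, that $\Fi$ vanishes on all densities, and that $\Heat_t$ is the identity.

Now let $\mu_t:=\bigl(1+\eps\min\{t,1\}(2x-1)\bigr){\rm d}x$ with $|\eps|\leq1/2$. For $T\leq1$ we have $\Act_T(\mu)=O(\eps^2T)$ and $\Ent(\mu_T)=\Ent(\mu_0)+\eps KT+O(\eps^2T)$. If $|\eps|$ is small and $\eps K<0$, this nonconstant curve satisfies \eqref{eq:EDI}.

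\subsection{Curves of maximal slope in general spaces}

In any space satisfying \eqref{eq:growth}, a solution of \eqref{eq:maxslope} with uniformly bounded densities is the heat flow, by Theorem~\ref{thm:known}(b) and Proposition~\ref{prop:bounded}. We do not know whether the bound on the densities can be dropped without assuming \eqref{eq:D} and \eqref{eq:P}. The last example does not decide this, because it concerns \eqref{eq:EDI} and not \eqref{eq:maxslope}.

\begin{thebibliography}{99}

\bibitem{Agueh} M.~Agueh, \emph{Existence of solutions to degenerate parabolic equations via the Monge--Kantorovich theory}, Adv. Differential Equations 10 (2005).

\bibitem{AHM} R.~Alvarado, P.~Haj\l asz, L.~Mal\'y, \emph{A simple proof of reflexivity and separability of $N^{1,p}$ Sobolev spaces}, Ann. Fenn. Math. 48 (2023).

\bibitem{ACDM} L.~Ambrosio, M.~Colombo, S.~Di Marino, \emph{Sobolev spaces in metric measure spaces: reflexivity and lower semicontinuity of slope}, Adv. Stud. Pure Math. 67 (2015).

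\bibitem{AES} L.~Ambrosio, M.~Erbar, G.~Savar\'e, \emph{Optimal transport, Cheeger energies and contractivity of dynamic transport distances in extended spaces}, Nonlinear Anal. 137 (2016).

\bibitem{AGS08} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Gradient flows in metric spaces and in the space of probability measures}, second edition, Birkh\"auser, 2008.

\bibitem{AGS13} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Density of Lipschitz functions and equivalence of weak gradients in metric measure spaces}, Rev. Mat. Iberoam. 29 (2013).

\bibitem{AGS14} L.~Ambrosio, N.~Gigli, G.~Savar\'e, \emph{Calculus and heat flow in metric measure spaces and applications to spaces with Ricci bounds from below}, Invent. Math. 195 (2014).

\bibitem{AmbrosioStefani} L.~Ambrosio, G.~Stefani, \emph{Heat and entropy flows in Carnot groups}, Rev. Mat. Iberoam. 36 (2020).

\bibitem{BCLS} D.~Bakry, T.~Coulhon, M.~Ledoux, L.~Saloff-Coste, \emph{Sobolev inequalities in disguise}, Indiana Univ. Math. J. 44 (1995).

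\bibitem{BGL} S.~Bobkov, I.~Gentil, M.~Ledoux, \emph{Hypercontractivity of Hamilton--Jacobi equations}, J. Math. Pures Appl. 80 (2001).

\bibitem{Cheeger} J.~Cheeger, \emph{Differentiability of Lipschitz functions on metric measure spaces}, Geom. Funct. Anal. 9 (1999).

\bibitem{Erbar} M.~Erbar, \emph{The heat equation on manifolds as a gradient flow in the Wasserstein space}, Ann. Inst. Henri Poincar\'e Probab. Stat. 46 (2010).

\bibitem{EFMM} M.~Erbar, D.~Forkert, J.~Maas, D.~Mugnolo, \emph{Gradient flow formulation of diffusion equations in the Wasserstein space over a metric graph}, Netw. Heterog. Media 17 (2022).

\bibitem{Gigli} N.~Gigli, \emph{On the heat flow on metric measure spaces: existence, uniqueness and stability}, Calc. Var. Partial Differential Equations 39 (2010).

\bibitem{GKO} N.~Gigli, K.~Kuwada, S.~Ohta, \emph{Heat flow on Alexandrov spaces}, Comm. Pure Appl. Math. 66 (2013).

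\bibitem{HK} P.~Haj\l asz, P.~Koskela, \emph{Sobolev met Poincar\'e}, Mem. Amer. Math. Soc. 145 (2000).

\bibitem{JKT} M.~Jacobs, I.~Kim, J.~Tong, \emph{The $L^1$-contraction principle in optimal transport}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 23 (2022).

\bibitem{JKO} R.~Jordan, D.~Kinderlehrer, F.~Otto, \emph{The variational formulation of the Fokker--Planck equation}, SIAM J. Math. Anal. 29 (1998).

\bibitem{Juillet} N.~Juillet, \emph{Diffusion by optimal transport in Heisenberg groups}, Calc. Var. Partial Differential Equations 50 (2014).

\bibitem{LierlSturm} J.~Lierl, K.-T.~Sturm, \emph{Neumann heat flow and gradient flow for the entropy on non-convex domains}, Calc. Var. Partial Differential Equations 57 (2018).

\bibitem{Lisini} S.~Lisini, \emph{Characterization of absolutely continuous curves in Wasserstein spaces}, Calc. Var. Partial Differential Equations 28 (2007).

\bibitem{OhtaSturm} S.~Ohta, K.-T.~Sturm, \emph{Heat flow on Finsler manifolds}, Comm. Pure Appl. Math. 62 (2009).

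\bibitem{Otto} F.~Otto, \emph{Dynamics of labyrinthine pattern formation in magnetic fluids: a mean-field theory}, Arch. Ration. Mech. Anal. 141 (1998).

\bibitem{OttoVillani} F.~Otto, C.~Villani, \emph{Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality}, J. Funct. Anal. 173 (2000).

\bibitem{Stefani} G.~Stefani, \emph{Generalized Bakry--\'Emery curvature condition and equivalent entropic inequalities in groups}, J. Geom. Anal. 32 (2022).

\end{thebibliography}

\end{document}
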